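\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Span}{\mathsf{Span}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\one}{\mathbf{1}}

\title{Optimal Integrality Gap for $k$-Matroid Intersection\\ via Local Ratio Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The natural linear program for finding a maximum weight common independent set of $k$ matroids is exact when $k=2$. Lee, Sviridenko, and Vondr\'ak conjectured that its integrality gap is at most $k-1$ for every $k\ge2$. This was known for unit weights, for partition matroids, and for $k=3$. The prices used in ex-ante prophet inequalities are designed to compete with this very program, but online they lose a factor of $k+1$. Can local ratio prices, which resemble them, give the right constant offline?

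We prove the conjecture with a deterministic polynomial time algorithm. The bound is tight whenever $k-1$ is a prime power. The same prices give a single-pass semi-streaming $(k+\epsilon)$-approximation for weighted $k$-matroid intersection, as conjectured by Garg, Jordan, and Svensson, and a $((\sqrt k+1)^2+\epsilon)$-approximation for monotone submodular objectives.
\end{abstract}

\section{Introduction}

Many algorithms and mechanisms start from a point that lies in several matroid polytopes, and have to turn it into one set that is independent in all the matroids. The integrality gap measures how much this step must lose.

\begin{defn}[Weighted $k$-matroid intersection]
We are given matroids $\M_1,\dots,\M_k$ on a ground set $N$ and weights $w\in\R_{\ge0}^N$. The task is to find a common independent set $I$ that maximizes $w(I)$. The \emph{natural LP} maximizes $w\cdot x$ over the intersection of the $k$ matroid polytopes. Its \emph{integrality gap} is the supremum, over all instances, of the ratio of the fractional optimum to the integral optimum.
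\end{defn}

The gap is $1$ for $k=2$~\cite{Edm70}, and the greedy algorithm shows that it is always at most $k$. For partition matroids it is at most $k-1$~\cite{Fur81,FKS93,CL12}. Lee, Sviridenko, and Vondr\'ak~\cite{LSV13} proved the bound $k-1$ for arbitrary matroids with unit weights, and conjectured it for all weights. Linhares et al.~\cite{LOSZ20} proved the case $k=3$ and left $k\ge4$ open. The question also appears in the work of Aharoni et al.~\cite{ABGK25} on fractional colorings.

Our prices resemble those in the work of Lee and Singla~\cite{LS18} on online contention resolution. They regard a fractional point as a correlated distribution over independent sets. Following Kleinberg and Weinberg~\cite{KW12}, they charge each element for the drop it causes in the \emph{remaining value} of the contracted matroid. This yields a guarantee against the LP, which duality converts into a rounding scheme. For $k$ matroids the best online guarantee of this kind loses a factor of $k+1$~\cite{KP26,MNV26}. An offline algorithm, however, can choose the order of the elements and postpone its decisions. We use both freedoms as follows:
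\begin{quote}
\emph{Build the remaining value in a forward pass, in an order dictated by the LP. Then select elements in a backward pass, making each one pay for the remaining value it destroys.}
\end{quote}
The backward pass loses nothing, whatever the order of the forward pass. So the method also applies when the order is adversarial, which gives our streaming results.

The model is set up in \S\ref{sec:model}. We state the theorems and outline their proofs in \S\ref{sec:results}, and discuss other work in \S\ref{sec:related}.

\subsection{Model}\label{sec:model}

It is no harder to let each matroid constrain only part of the ground set.

\begin{defn}[Matchoid]
A \emph{$k$-matchoid} on $N$ consists of matroids $\M_1,\dots,\M_m$ on ground sets $N_1,\dots,N_m\subseteq N$ such that $J(e):=\{j: e\in N_j\}$ satisfies $1\le|J(e)|\le k$ for every $e\in N$. A set $I$ is \emph{feasible} if $I\cap N_j$ is independent in $\M_j$ for all $j$. The matchoid is \emph{split} if some subfamily of the sets $N_j$ partitions $N$.
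\end{defn}

An intersection of $k$ matroids is a split $k$-matchoid. We write $\calF$ for the family of feasible sets, $n=|N|$, and $\nu=\max_{I\in\calF}|I|$. Let $P(\M_j)$ be the independent set polytope of $\M_j$. The natural LP is
\begin{equation}\label{eq:lp}
\LP(w):=\max\{w\cdot x: x\in Q\},\qquad Q:=\{x\in\R^N: x|_{N_j}\in P(\M_j)\text{ for all }j\}.
\end{equation}
Matroids are given by independence oracles. We assume that $k\ge2$. We also assume that no matroid has a loop, since a loop can be deleted without changing either optimum.

In the \emph{streaming} model the elements arrive once, in adversarial order, and the algorithm knows an upper bound $n$ on their number. It may query its oracles only on the arriving element and the elements it has stored. It outputs a feasible set at the end. In both models, an $\alpha$-approximation obtains at least $1/\alpha$ times the optimum.

\paragraph*{Example: Rank~$1$ matroids}
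If every $\M_j$ has rank~$1$, then the elements are hyperedges on the vertex set $[m]$, and feasible sets are matchings. The local ratio method keeps a price $p_j$ on each vertex, initially $0$. On processing $e$, it computes the \emph{gain} $g=w_e-\sum_{j\in J(e)}p_j$. If $g>0$, it pushes $e$ on a stack and raises the price of each vertex of $e$ by $g$. Finally it pops the stack and builds a matching greedily.

The matching weighs at least the total gain. Indeed, every skipped edge meets a selected edge that was pushed later, and the weight of that edge covers the gains of all earlier pushed edges it meets. On the fractional side, pushing $e$ lowers the reduced weight of each edge meeting $e$. The $x$-mass of these edges, including $e$, is at most $k-(k-1)x_e$. One should therefore process edges with large $x_e$ first. This is the fractional local ratio argument of Chan and Lau~\cite{CL12}.

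\subsection{Results and Techniques}\label{sec:results}

Throughout the paper,
\[
\gamma:=\begin{cases}k-1&\text{for a split $k$-matchoid,}\\ k-1+1/k&\text{for any other $k$-matchoid.}\end{cases}
\]

\begin{theorem}\label{thm:main}
There is a deterministic polynomial time algorithm that, given a $k$-matchoid and rational weights $w\ge0$, returns a feasible set $I$ with $w(I)\ge\LP(w)/\gamma$. In particular, the integrality gap of weighted $k$-matroid intersection is at most $k-1$.
\end{theorem}

Duality turns this into a guarantee for each element.

\begin{corollary}\label{cor:round}
Given a rational $x\in Q$, one can sample in polynomial time a feasible set $I$ such that $\Pr[e\in I]=x_e/\gamma$ for every $e\in N$.
\end{corollary}

For instance, let $\chi=\max_j\max_{S\neq\emptyset}|S|/r_j(S)$ be the largest fractional chromatic number among $k$ matroids on $N$, where $r_j$ is the rank function of $\M_j$. Taking $x\equiv1/\chi$ shows that their intersection has fractional chromatic number at most $(k-1)\chi$.

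The bound $k-1+1/k$ for general matchoids was also conjectured in~\cite{LSV13}. We recall a 2026 preprint of Cong and Zhao that announces this bound for matchoids, and hence for intersections, but we have not been able to verify the reference. We claim no priority for that bound, and its proof may share steps with ours. The point of Theorem~\ref{thm:main} is the tight constant $k-1$.

Our second theorem is for an order that the algorithm does not control.

\begin{theorem}\label{thm:stream}
For every $k$-matchoid and $\epsilon\in(0,1/2]$, there are deterministic single-pass polynomial time algorithms that achieve
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item a $(1+\epsilon)k$-approximation for nonnegative linear objectives, storing $O(\nu\epsilon^{-1}\log(n/\epsilon))$ elements;
\item a $(1+\epsilon)(\sqrt k+1)^2$-approximation for monotone submodular objectives $f$ with $f(\emptyset)=0$, storing $O(\nu\sqrt k\log(nk/\epsilon))$ elements.
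\end{enumerate}
\end{theorem}

Garg, Jordan, and Svensson~\cite{GJS23} obtained these ratios for two matroids, and conjectured the ratio in (i) for $k$ matroids. For general $k$, the best ratios we know of were $\min\{k^2+\epsilon,\ 2k-1+2\sqrt{k(k-1)}\}$ for linear objectives~\cite{CS14,Ash11} and $4k$ for submodular ones~\cite{CK15,CGQ15}.

\paragraph*{Optimality of $k-1$ and $k-1+1/k$}
The standard examples~\cite{Fur81} show that Theorem~\ref{thm:main} is tight when $q=k-1$ is a prime power. Let $N$ be the $q^2$ points of the affine plane of order $q$, with unit weights. Each of the $k$ parallel classes of lines defines a partition matroid, which allows one point per line. Any two points share a line, so the integral optimum is $1$. The point $x\equiv1/q$ lies in $Q$ and has value $k-1$.

For matchoids, put a rank~$1$ matroid on each line of the projective plane of order $q$. The integral optimum is again $1$, and $x\equiv1/k$ has value $(k^2-k+1)/k$. For other values of $k$ we prove only the upper bounds.

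\paragraph*{Our techniques}
Both halves of the rank~$1$ argument need to be replaced. The forward pass has a natural analogue, due to Garg et al.~\cite{GJS23}. Each matroid keeps its own weights on the stack, and the price of an element is its critical value under those weights. The difficulty is to extract a feasible set that is worth the total gain. Popping greedily fails already for a triangle (\S\ref{app:triangle}). For two matroids, Garg et al.\ use matroid kernels, and they show that the analogous kernels need not exist for three.

We instead treat the part of the stack that has not yet been popped as the future input of a prophet inequality. A selected set is charged for the remaining value it destroys there. An element is skipped only if, in some matroid, it has stopped contributing to the remaining value. In that case the selected set has already been charged the element's gain, and popping the element refunds that charge. This argument does not depend on the number of matroids.

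To get from $k$ to $k-1$ we must always find an unprocessed element with $x_e\ge1/(k-1)$. We re-solve an LP after each step. It maximizes weight minus the expected charge, where in each matroid $x$ is viewed as a distribution over independent sets. In this LP every matroid has a private copy of each stacked element. Private variables cannot help to determine the shared ones, so F\"uredi's counting argument~\cite{Fur81,CL12} for extreme points still applies.

\subsection{Further Related Work}\label{sec:related}

The fractional local ratio method is due to Bar-Yehuda et al.~\cite{BHNSS06}. Parekh and Pritchard~\cite{PP14} proved the bounds $\gamma$ for hypergraph $b$-matching, and our split condition is modeled on their bipartiteness condition.

Local search gives a $(k-1+\epsilon)$-approximation for weighted $k$-matroid intersection~\cite{LSV10}, and better ratios are known for large $k$~\cite{ST25}. These guarantees compare with the integral optimum and do not bound the gap. Contention resolution schemes~\cite{CVZ14} do bound the gap. The schemes of MacRury, Nuti, and Vondr\'ak~\cite{MNV26}, which are built from ex-ante prophet inequalities, lose $k+1$ in adversarial order and $k/(1-e^{-k})$ in random order. Corollary~\ref{cor:round} is not such a scheme, since it may select any element rather than only those in a random active set.

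Local ratio was brought to streaming by Paz and Schwartzman~\cite{PS19}, for matchings and hypergraph matchings. Levin and Wajc~\cite{LW21} extended it to submodular objectives. In \S\ref{sec:stream} we use their ideas of requiring a multiplicative margin, pruning small gains, and using marginal values as weights.

\section{Rounding Assuming an LP-Relative Algorithm}\label{sec:duality}

Here we derive Corollary~\ref{cor:round} from Theorem~\ref{thm:main}. The argument is that of Carr and Vempala~\cite{CV02}, as used for contention resolution in~\cite{CVZ14,LS18}. Fix a nonzero $x\in Q$.

\subsection{The Dual Program}

For a nonempty family $\calF'\subseteq\calF$, consider the program
\begin{equation}\label{eq:primal}
\max\Big\{\alpha:\ \sum_{I\in\calF':\,e\in I}\lambda_I\ge\alpha x_e\ \ \forall e\in N,\quad \sum_{I\in\calF'}\lambda_I=1,\quad\lambda\ge0\Big\}
\end{equation}
and its dual
\begin{equation}\label{eq:dual}
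\min\{\mu:\ y(I)\le\mu\ \ \forall I\in\calF',\quad y\cdot x=1,\quad y\ge0\}.
\end{equation}
For any $y\ge0$, Theorem~\ref{thm:main} finds $I\in\calF$ with $y(I)\ge\LP(y)/\gamma\ge y\cdot x/\gamma$. So for $\calF'=\calF$ both programs have value at least $1/\gamma$. Sampling from $\lambda$ selects each $e$ with probability at least $x_e/\gamma$. Dropping each selected element with a suitable probability gives equality.

\subsection{Finding the Distribution Efficiently}

The system
\[
y\ge0,\qquad y(I)\le y\cdot x/\gamma-1\quad\forall I\in\calF
\]
has no solution, and the algorithm of Theorem~\ref{thm:main} is a separation oracle for it. In polynomial time, the ellipsoid method~\cite{GLS88} therefore produces a family $\calF'$ whose constraints are already infeasible. If \eqref{eq:dual} had value below $1/\gamma$ for this $\calF'$, then a large multiple of its optimal $y$ would satisfy all those constraints. Hence \eqref{eq:primal} has value at least $1/\gamma$ for $\calF'$, and it is small enough to solve directly. \qed

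\section{Local Ratio Prices for $k$ Matroids}\label{sec:prices}

We now prove Theorems~\ref{thm:main} and~\ref{thm:stream}. They share the backward pass of \S\ref{sec:extract} and differ in how they build the stack.

\subsection{Notation}

Let $r_j$ and $\Span_j$ be the rank and span functions of $\M_j$, and let $r_j(X\mid A)=r_j(X\cup A)-r_j(A)$. When a set is used in $\M_j$, it is first intersected with $N_j$.

A \emph{stack} $S$ is a sequence of distinct elements. Each $e\in S$ carries a \emph{gain} $g(e)\ge0$ and a \emph{local weight} $c_j(e)\ge0$ for each $j\in J(e)$. Write $g(S)$ for the total gain, and let $S_{j,\lambda}=\{e\in S\cap N_j:c_j(e)>\lambda\}$.

\begin{defn}
For a stack $S$, a set $A$, and an element $e\in N_j$, define the \emph{remaining value} and the \emph{price}
\[
R_j(A,S):=\int_0^\infty r_j(S_{j,\lambda}\mid A)\,d\lambda,\qquad
b_j(e\mid A,S):=\int_0^\infty\one\big[e\in\Span_j(A\cup S_{j,\lambda})\big]\,d\lambda .
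\]
\end{defn}

By the greedy algorithm, $R_j(A,S)$ is the largest $c_j$-weight of a subset of $S$ that is independent in $\M_j/A$. The price is infinite exactly when $e\in\Span_j(A)$. Otherwise it is $0$ or one of the local weights. Both quantities are computable in polynomial time. We use the following standard facts (cf.~\cite{KW12}).

\begin{claim}\label{clm:facts}
Let $e\in N_j$.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item The price $b_j(e\mid A,S)$ does not decrease when elements are added to $A$ or to $S$.
\item If $e\notin\Span_j(A)$, then $R_j(A,S)-R_j(A+e,S)=b_j(e\mid A,S)$.
\item If $e\notin S$ is added to $S$ with local weight $c_j(e)$, then
\[R_j(A,S+e)-R_j(A,S)=\big(c_j(e)-b_j(e\mid A,S)\big)^+.\]
\item If $O\subseteq N_j$ is independent in $\M_j$, then $\sum_{o\in O}b_j(o\mid\emptyset,S)\le R_j(\emptyset,S)$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) is monotonicity of the span. For (b), take $X=S_{j,\lambda}$ and integrate
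\[
r_j(X\mid A)-r_j(X\mid A+e)=1-r_j(\{e\}\mid A\cup X)=\one[e\in\Span_j(A\cup X)].
\]
For (c), adding $e$ raises $r_j(S_{j,\lambda}\mid A)$ by one exactly when $\lambda<c_j(e)$ and $e\notin\Span_j(A\cup S_{j,\lambda})$. The levels $\lambda$ at which $e$ is spanned form an initial interval of length $b_j(e\mid A,S)$. For (d), $\Span_j(S_{j,\lambda})$ contains at most $r_j(S_{j,\lambda})$ elements of $O$, and we integrate over $\lambda$.
\end{proof}

\subsection{Reducing to Funded Stacks}\label{sec:extract}

For a stack $S=(e_1,\dots,e_s)$, let $S^t=(e_1,\dots,e_t)$.

\begin{defn}
The stack $S$ is \emph{funded} by weights $w$ if for every $t$, with $e=e_t$ and $\beta_j=b_j(e\mid\emptyset,S^{t-1})$,
\begin{equation}\label{eq:funded}
c_j(e)\ge\beta_j+g(e)\quad\text{for all }j\in J(e),\qquad\text{and}\qquad w_e\ge g(e)+\sum_{j\in J(e)}\beta_j .
\end{equation}
\end{defn}

Both of our algorithms use the update of~\cite{GJS23}. Given the current stack $S$ and a new element $e$, they compute
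\begin{equation}\label{eq:gain}
\beta_j:=b_j(e\mid\emptyset,S)\quad(j\in J(e)),\qquad g(e):=w_e-\sum_{j\in J(e)}\beta_j .
\end{equation}
If $g(e)>0$, they may \emph{push} $e$, which means appending it to $S$ with $c_j(e):=\beta_j+g(e)$. Pushing keeps a stack funded. By Claim~\ref{clm:facts}(a), so does deleting elements from it.

The next lemma is the main step of the paper.

\begin{lemma}\label{lem:extract}
Given a funded stack $S$, one can find in polynomial time a feasible set $I\subseteq S$ with $w(I)\ge g(S)$.
\end{lemma}
\begin{proof}
Start with $I=\emptyset$. For $t=s,s-1,\dots,1$, add $e_t$ to $I$ if and only if
\begin{equation}\label{eq:rule}
b_j(e_t\mid I,S^{t-1})<c_j(e_t)\qquad\text{for every }j\in J(e_t).
\end{equation}
An added element has finite prices, so it is not spanned by $I$ in any matroid. Thus $I$ stays feasible.

Define the \emph{charge} of a set in $\M_j$, and its net value, by
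\[
C_j^t(I):=R_j(\emptyset,S^t)-R_j(I,S^t),\qquad V^t(I):=w(I)-\sum_{j=1}^m C_j^t(I).
\]
Then $V^s(\emptyset)=0$, and $V^0(I)=w(I)$ for every $I$. So it suffices to show that if step $t$ turns $I$ into $I'$, then $V^{t-1}(I')\ge V^t(I)+g(e_t)$.

Let $e=e_t$. For $j\notin J(e)$ we have $C_j^{t-1}(I')=C_j^t(I)$. For $j\in J(e)$, write
\[
\beta_j=b_j(e\mid\emptyset,S^{t-1})\qquad\text{and}\qquad p_j=b_j(e\mid I,S^{t-1}).
\]
We have $p_j\ge\beta_j$ by Claim~\ref{clm:facts}(a), and $c_j(e)\ge\beta_j$ by \eqref{eq:funded}. Applying Claim~\ref{clm:facts}(c) with $A=\emptyset$ and with $A=I$ gives
\begin{equation}\label{eq:refund}
C_j^t(I)-C_j^{t-1}(I)=(c_j(e)-\beta_j)-(c_j(e)-p_j)^+=\min\{c_j(e),p_j\}-\beta_j\ \ge\ 0 .
\end{equation}

Suppose $e$ is skipped, so that $I'=I$. Then $p_j\ge c_j(e)$ for some $j\in J(e)$. For this $j$, the difference in \eqref{eq:refund} is $c_j(e)-\beta_j\ge g(e)$. It is nonnegative for all other $j$. Hence $V^{t-1}(I)\ge V^t(I)+g(e)$.

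Suppose $e$ is added. Then $p_j<c_j(e)$ for all $j\in J(e)$. Claim~\ref{clm:facts}(b) and \eqref{eq:refund} give
\[
C_j^{t-1}(I+e)=C_j^{t-1}(I)+p_j=C_j^t(I)+\beta_j .
\]
Hence $V^{t-1}(I+e)-V^t(I)=w_e-\sum_{j\in J(e)}\beta_j$, which is at least $g(e)$ by \eqref{eq:funded}.
\end{proof}

It remains to build funded stacks of large total gain.

\subsection{Chosen Order}\label{sec:chosen}

The algorithm for Theorem~\ref{thm:main} maintains a stack $S$ and a set $U\subseteq N\setminus S$ of unprocessed elements. We measure its progress by the \emph{residual LP}. This has a variable $x_e$ for each $e\in U$, and a separate vector of variables $z_j\in\R^{S\cap N_j}$ for each matroid:
\begin{equation}\label{eq:res}
\begin{aligned}
\Phi(U,S):=\max\quad&\sum_{e\in U}w_ex_e+\sum_{j=1}^m\big(c_j\cdot z_j-R_j(\emptyset,S)\big)\\
\text{s.t.}\quad&(x|_{U\cap N_j},\,z_j)\in P\big(\M_j|((U\cup S)\cap N_j)\big)\qquad\text{for all }j .
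\end{aligned}
\end{equation}
Observe that $\Phi(N,\emptyset)=\LP(w)$, and that $\Phi(\emptyset,S)=0$ for every stack $S$.

The algorithm starts with $U=N$ and an empty stack. While $U\ne\emptyset$, it does the following.
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item Find an optimal vertex $(x,z)$ of \eqref{eq:res}.
\item If $x_e=0$ for some $e\in U$, remove $e$ from $U$ and begin the next iteration.
\item Otherwise, choose $e\in U$ with the largest $x_e$, remove it from $U$, and compute $g(e)$ by \eqref{eq:gain}. Push $e$ if $g(e)>0$, and discard it otherwise.
\end{enumerate}
It then applies Lemma~\ref{lem:extract} to the final stack.

Step~2 does not lower $\Phi$. Lemmas~\ref{lem:discard} and~\ref{lem:push} bound the effect of the two outcomes of Step~3.

\begin{lemma}\label{lem:discard}
If $g(e)\le0$, then $\Phi(U-e,S)\ge\Phi(U,S)$.
\end{lemma}
\begin{proof}
Fix $j\in J(e)$. The point $(x|_{U\cap N_j},z_j)$ is the vector of marginals of a random independent set $A\cup T$ of $\M_j$, with $A\subseteq U$ and $T\subseteq S$. Since $T$ is independent in $\M_j/A$, we have $c_j(T)\le R_j(A,S)$.

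Let $T'\subseteq S$ be a maximum $c_j$-weight independent set of $\M_j/(A-e)$. If $e\notin A$, then $c_j(T')\ge c_j(T)$. If $e\in A$, then Claim~\ref{clm:facts}(a) and (b) give
\[
c_j(T')=R_j(A,S)+b_j(e\mid A-e,S)\ge c_j(T)+\beta_j .
\]
Let $z'_j$ be the vector of marginals of $T'$. As $\Pr[e\in A]=x_e$, we get $c_j\cdot z_j'\ge c_j\cdot z_j+x_e\beta_j$. For $j\notin J(e)$ let $z'_j=z_j$.

The set $(A-e)\cup T'$ is always independent, so $(x|_{U-e},z')$ is feasible for $\Phi(U-e,S)$. Its value exceeds $\Phi(U,S)$ by at least $x_e\big(\sum_{j\in J(e)}\beta_j-w_e\big)=-x_e\,g(e)\ge0$.
\end{proof}

\begin{lemma}\label{lem:push}
If $e$ is pushed, then $\Phi(U-e,S+e)\ge\Phi(U,S)-\big(k-(k-1)x_e\big)\,g(e)$.
\end{lemma}
\begin{proof}
Let $d=|J(e)|$. For each $j\in J(e)$, give the new variable $z_j(e)$ the value $x_e$, and leave all other variables as they are. Each matroid sees the same vector as before, so this solution is feasible. By Claim~\ref{clm:facts}(c), $R_j(\emptyset,S+e)=R_j(\emptyset,S)+g(e)$ for $j\in J(e)$. The objective therefore changes by
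\[
-w_ex_e+x_e\sum_{j\in J(e)}\big(\beta_j+g(e)\big)-d\,g(e)=-\big(x_e+d(1-x_e)\big)\,g(e).
\]
The lemma follows because $d\le k$ and $x_e\le1$.
\end{proof}

We need one more lemma, which we prove after the theorem.

\begin{lemma}\label{lem:vertex}
Let $(x,z)$ be a vertex of \eqref{eq:res} with $U\neq\emptyset$ and $x_e>0$ for all $e\in U$. Then some $e\in U$ has $x_e\ge1/k$. If the matchoid is split, then some $e\in U$ has $x_e\ge1/(k-1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:vertex}, the element chosen in Step~3 satisfies $k-(k-1)x_e\le\gamma$. So by Lemmas~\ref{lem:discard} and~\ref{lem:push}, the quantity $\Phi(U,S)+\gamma\,g(S)$ never decreases. It starts at $\LP(w)$ and ends at $\gamma\,g(S)$. The final stack is funded, so Lemma~\ref{lem:extract} returns a feasible set with
\[
w(I)\ge g(S)\ge\LP(w)/\gamma .
\]

For the running time, scale $w$ to be integral. By induction, every local weight $c_j(e)$ is an integer in $[0,w_e]$, so the numbers do not grow. There are $n$ iterations. Matroid polytopes have polynomial time separation oracles, so an optimal vertex of \eqref{eq:res} can be found in polynomial time~\cite{GLS88}.
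\end{proof}

For Lemma~\ref{lem:vertex} we use the standard uncrossing property of a matroid polytope (see~\cite[Chapter~5]{LRS11}). If $y\in P(\M)$, then there is a chain $\emptyset=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_h$ of subsets of the support of $y$, with $y(L_i)=r(L_i)$ for all $i$, whose indicator vectors span those of all tight subsets of the support. Call the sets $L_i\setminus L_{i-1}$ the \emph{blocks} of $y$. They have two properties:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item The blocks are disjoint, and $y(B)$ is a positive integer for each block $B$.
\item If a vector $u$ vanishes outside the support of $y$ and sums to zero on each block, then $y\pm\delta u\in P(\M)$ for all small $\delta>0$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:vertex}]
Assume that $x_e<1/(k-1)$ for all $e\in U$, as otherwise we are done. For each $j$, take the blocks of $(x|_{U\cap N_j},z_j)$. Call a block \emph{pure} if it is contained in $U$. Let $\calB$ be the collection of pure blocks of all the matroids, with repetitions if a set is a block of several of them.

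We first show that the vectors $\one_B$, $B\in\calB$, span $\R^U$. If not, some nonzero $u\in\R^U$ sums to zero on every pure block. Each other block of $\M_j$ contains a stacked element $e'$ with $z_j(e')>0$. The variable $z_j(e')$ occurs in no other block of $\M_j$ and in no other matroid. So we can choose one such variable in each of these blocks, and extend $u$ to the chosen variables so that it sums to zero on every block. We extend it by zero elsewhere. Then $(x,z)\pm\delta u$ is feasible for small $\delta$, which is impossible at a vertex. Hence the vectors span $\R^U$, and $|\calB|\ge|U|$.

Each $B\in\calB$ has $x(B)\ge1$, so our assumption gives $|B|\ge k$. Each $e\in U$ lies in at most one block of each matroid in $J(e)$. Therefore
\[
k|U|\ \ge\ \sum_{B\in\calB}|B|\ \ge\ k|\calB|\ \ge\ k|U|,
\]
and equality holds throughout. In particular, every pure block has exactly $k$ elements, so one of them has $x_e\ge1/k$. This proves the first statement.

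Equality has two further consequences. First, $|\calB|=|U|$, so the vectors $\one_B$ are linearly independent. Second, every $e\in U$ has $|J(e)|=k$ and lies in a pure block of each matroid in $J(e)$. Now suppose the matchoid is split. Let $\calB_0\subseteq\calB$ consist of the pure blocks of the matroids whose ground sets partition $N$. Every $e\in U$ lies in exactly one block of $\calB_0$, and so
\[
(k-1)\sum_{B\in\calB_0}\one_B\ =\ (k-1)\,\one_U\ =\sum_{B\in\calB\setminus\calB_0}\one_B .
\]
This contradicts linear independence. So our assumption is false for split matchoids.
\end{proof}

\subsection{Adversarial Order}\label{sec:stream}

We now prove Theorem~\ref{thm:stream}. Let $f$ be monotone and submodular with $f(\emptyset)=0$, which includes the linear case. The algorithm has a parameter $a\in(0,1]$. It keeps a stack $S$ and the largest gain $g_{\max}$ pushed so far, initially $0$. Let
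\[
\theta:=\frac{\epsilon a\,g_{\max}}{4n}.
\]
A positive gain belongs to \emph{class} $i\in\mathbb Z$ if it lies in $[2^i,2^{i+1})$. Class $i$ is \emph{dead} if $2^{i+1}\le\theta$. Since $\theta$ never decreases, a dead class stays dead.

When $e$ arrives, the algorithm records $w_e:=f(S+e)-f(S)$ and computes $\beta_j$ and $g(e)$ by \eqref{eq:gain}. It pushes $e$ if
\[
g(e)>0,\qquad g(e)\ge a\sum_{j\in J(e)}\beta_j,\qquad\text{and the class of $g(e)$ is not dead.}
\]
It then updates $g_{\max}$ and deletes all elements of dead classes from $S$. The stack is always funded by the recorded weights. At the end, the algorithm outputs the set $I$ given by Lemma~\ref{lem:extract}.

Let $S^*$ be the sequence of all elements ever pushed, and let $G=g(S^*)\ge g_{\max}$. From now on $\theta$ denotes its final value. The margin condition implies
\begin{equation}\label{eq:margin}
w_e\le(1+1/a)\,g(e)\le2g(e)/a\qquad\text{for all }e\in S^*.
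\end{equation}

\begin{lemma}\label{lem:memory}
The stack always has $O\big((\nu/a)\log(n/(a\epsilon))\big)$ elements, and $w(I)\ge(1-\epsilon)G$.
\end{lemma}
\begin{proof}
Let $K_i$ be the elements of $S^*$ in class $i$. None of them is deleted before the class dies, and none is pushed afterwards. So they are all on the stack together at some moment, and they form a funded stack. By Lemma~\ref{lem:extract} and \eqref{eq:margin},
\[
2^i|K_i|\le g(K_i)\le\nu\cdot\frac2a\cdot2^{i+1}.
\]
Hence $|K_i|\le4\nu/a$. At any time, $O(\log(n/(a\epsilon)))$ classes are both nonempty and not dead, which gives the memory bound. Summing the bound on $g(K_i)$ over the dead classes shows that the deleted gain is at most $4\nu\theta/a\le\epsilon G$. Lemma~\ref{lem:extract}, applied to the final stack, gives the second statement.
\end{proof}

\begin{lemma}\label{lem:opt}
Every feasible set $O$ satisfies $w(O)\le\big((1+a)k+\epsilon\big)G$.
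\end{lemma}
\begin{proof}
Let $p_j(e)=b_j(e\mid\emptyset,S^*)$. We claim that every element satisfies
\begin{equation}\label{eq:cover}
w_e\le(1+a)\sum_{j\in J(e)}p_j(e)+\theta .
\end{equation}
If $e$ was not pushed, then $g(e)\le a\sum_j\beta_j$ or $g(e)\le\theta$. Also $\beta_j\le p_j(e)$ by Claim~\ref{clm:facts}(a), so \eqref{eq:cover} holds. If $e$ was pushed, then $e\in S^*$ gives $p_j(e)\ge c_j(e)$. Since $w_e\le\sum_{j\in J(e)}c_j(e)$, again \eqref{eq:cover} holds.

Next, build $S^*$ one element at a time. The elements preceding $e$ in $S^*$ include the stack that $e$ saw on arrival. By Claim~\ref{clm:facts}(a) and (c), adding $e$ therefore raises the remaining value in $\M_j$ by at most $c_j(e)-\beta_j=g(e)$ if $j\in J(e)$, and by nothing otherwise. Thus $\sum_jR_j(\emptyset,S^*)\le kG$.

Summing \eqref{eq:cover} over $O$ and using Claim~\ref{clm:facts}(d) gives $w(O)\le(1+a)kG+n\theta$. Finally, $n\theta\le\epsilon G$.
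\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
If $f$ is linear, then $w_e=f(\{e\})$. Take $a=\epsilon$. Lemmas~\ref{lem:memory} and~\ref{lem:opt} give the ratio $((1+\epsilon)k+\epsilon)/(1-\epsilon)=(1+O(\epsilon))k$.

For general $f$, take $a=1/\sqrt k$. When an element $e\in I$ arrived, all earlier elements of $I$ were on the stack. So submodularity gives $f(I)\ge w(I)\ge(1-\epsilon)G$.

The stack seen by any element consists of earlier elements of $S^*$. Submodularity therefore also gives $f(S^*)\le w(S^*)$, and $f(S^*+e)-f(S^*)\le w_e$ for $e\notin S^*$. By monotonicity, \eqref{eq:margin}, and Lemma~\ref{lem:opt}, every feasible $O$ satisfies
\[
f(O)\le w(S^*)+w(O)\le\big(1+1/a+(1+a)k+\epsilon\big)G=\big((\sqrt k+1)^2+\epsilon\big)G .
\]
In both cases, rescaling $\epsilon$ by a constant completes the proof.
\end{proof}

\appendix
\section{Illustrative Examples}

\subsection{The Backward Pass on a Triangle}\label{app:triangle}

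Consider the graphic matroid of a triangle whose edges $e_1,e_2,e_3$ have weights $10,1,2$ and are pushed in this order. Their prices are $0,0,1$. Their gains are therefore $10,1,1$, and their local weights are $10,1,2$. Popping greedily selects $e_3$ and $e_2$, which together span $e_1$. It collects $3$, although the total gain is $12$.

Rule \eqref{eq:rule} also selects $e_3$. Once $e_3$ is contracted, $e_2$ is parallel to $e_1$. The price of $e_2$ is then $10$, so it is skipped. The rule goes on to select $e_1$ and collects $12$.

\subsection{Why the Order Matters}

Take unit weight elements $e_0,e_1,\dots,e_k$, and let the only circuit of $\M_j$ be $\{e_0,e_j\}$. If $e_0$ is processed first, it is pushed with gain $1$, and every other element then has gain $0$. The stack is worth $1$, while the optimum is $k$. So in an arbitrary order the factor $k$ is the best possible for this forward pass. In \S\ref{sec:chosen}, the first LP solution has $x_{e_0}=0$, so $e_0$ is discarded and the algorithm finds the optimum.

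\end{document}
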